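\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[lemma]{Problem}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\prog}{\mathrm{progress}}

\title{Incremental Mincost Flow in Nearly Linear Time\\ on Slightly Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

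\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that detects, exactly, the first moment at which an $n$-vertex directed graph undergoing $m$ edge insertions has a circulation of cost at most a given threshold. For polynomially bounded costs and capacities its total time is $\Ot(m)+n^{1+o(1)}$, where $\Ot(\cdot)$ hides $\poly\log m$ factors. The amortized update time is therefore polylogarithmic whenever $m\ge n^{1+\delta}$ for a constant $\delta>0$. Van den Brand, Liu, and Sidford introduced this problem and solved it in time $m^{1+o(1)}\sqrt n$, and the best bound since is $m\cdot\exp(O(\log^{20/21}m\log\log m))$.

As consequences, we maintain a $(1-\eps)$-approximate incremental maximum flow in total time $(\Ot(m)+n^{1+o(1)})\eps^{-1}$, and we solve static maximum flow and minimum cost flow exactly in time $\Ot(m)+n^{1+o(1)}$. For the static problems, nearly linear time was previously known only from $m\approx n^{1.5}$ upwards. The algorithms are randomized, and an adaptive adversary may see their entire state. They use a dynamic minimum ratio cycle data structure as a black box, but call it far fewer times than there are edges.
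\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:intro}

A dynamic graph algorithm keeps the answer to a graph problem up to date while the graph changes. The usual goal is polylogarithmic time per update. This goal was reached long ago for connectivity and minimum spanning trees, but not for flows in directed capacitated graphs.

For graphs undergoing edge insertions, van den Brand, Liu, and Sidford \cite{BLS23} identified a central problem, \emph{incremental thresholded mincost flow}. Incremental cycle detection reduces to it, as do the approximate incremental versions of maximum flow (maxflow), weighted bipartite matching, and $s$-$t$ shortest path. They solved it in total time $m^{1+o(1)}\sqrt n$ by making the interior point method (IPM) of \cite{CKL22} dynamic. Better data structures for the same IPM then brought the time down to $m\cdot\exp(O(\log^{167/168}m\log\log m))$ \cite{CKL24}, and recently to $m\cdot\exp(O(\log^{20/21}m\log\log m))$ \cite{KMPS26}.

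These algorithms pay a superpolylogarithmic factor for every edge. Removing that factor is difficult even when the whole graph is known in advance. Static mincost flow can be solved in time $\Ot(m+n^{1.5})$ \cite{BLL21}, and to our knowledge no nearly linear bound was known for general graphs with, say, $n^{1.4}$ edges.

We show that the subpolynomial factor has to be paid only once per \emph{vertex}. This gives nearly linear time at every polynomial density, for both the incremental and the static problem. As in \cite{BLS23}, the insertions may be chosen by an \emph{adaptive adversary} who sees all past random choices.

\paragraph{Paper overview.} Section~\ref{sec:results} states the results and Section~\ref{sec:related} discusses earlier work. Section~\ref{sec:overview} explains the approach, and Section~\ref{sec:prelim} lists the known results we use. Section~\ref{sec:outer} reduces the main theorem to a problem we call saturation. Section~\ref{sec:ds} builds three data structures, and Section~\ref{sec:sat} uses them to solve saturation.

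\subsection{Results}
\label{sec:results}

\begin{prob}[Incremental thresholded mincost flow \cite{BLS23}]
\label{prob:threshold}
The input is a set $V$ of $n$ vertices, an integer $F$, and $m$ directed edges that arrive one at a time. Each edge has an integral cost and a nonnegative integral capacity, both polynomially bounded in $m$. After each arrival, decide whether some circulation respects the capacities and has cost at most $F$.
\end{prob}

\begin{theorem}[Incremental mincost flow]
\label{thm:main}
Problem~\ref{prob:threshold} can be solved, with high probability (whp.)\ against an adaptive adversary, in total time
\[
\Ot(m)+n\cdot\exp\big(O(\log^{167/168}m\log\log m)\big)\;\le\;\Ot(m)+n^{1+o(1)} .
\]
When the answer first becomes ``yes'', the algorithm returns a feasible integral circulation of cost at most $F$.
\end{theorem}

The power of $\log m$ is an absolute constant. In particular, for $m\ge n^{1+\delta}$ it does not depend on $\delta$, and the bound is optimal up to this fixed polylogarithmic factor. Taking unit capacities, costs $-1$, and $F=-1$ gives the same bound for incremental cycle detection. Standard reductions give two further results.

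\begin{theorem}[Incremental approximate maxflow]
\label{thm:maxflow}
Let $\eps\in(0,1)$. In a directed graph undergoing $m$ edge insertions with polynomially bounded integral capacities, a $(1-\eps)$-approximate $s$-$t$ maxflow can be maintained, whp.\ against an adaptive adversary, in total time $(\Ot(m)+n^{1+o(1)})\eps^{-1}$.
\end{theorem}

\begin{corollary}[Static mincost flow]
\label{cor:static}
Exact maxflow and mincost flow with polynomially bounded integral costs, capacities, and demands can be computed whp.\ in time $\Ot(m)+n^{1+o(1)}$.
\end{corollary}

The ideal statement would be $\Ot(m)$ time on all graphs, and we do not prove it. When $m/n$ is a sufficiently small subpolynomial quantity, Theorem~\ref{thm:main} does not improve on \cite{KMPS26}. The algorithms of \cite{CKL24,KMPS26} are also deterministic, while ours is not.

\subsection{Related work}
\label{sec:related}

\paragraph{Mincost flow via IPMs.} The $\Ot(m+n^{1.5})$ algorithms \cite{BLN20,BLL21} follow the weighted central path of Lee and Sidford \cite{LS14}, and they use expander decompositions to find the edges whose slack has changed. We borrow both themes: a few important edges receive a large weight, and expanders are used to watch the others. The almost linear algorithm of \cite{CKL22} instead solves a sequence of min-ratio cycle problems. Other routes to almost linear time, in general or on dense graphs, appear in \cite{BCK24b,LW26,HJS26}.

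\paragraph{Dynamic graph algorithms.} The closest works are \cite{BLS23,CKL24,KMPS26}. We use the min-ratio cycle solver of \cite{CKL24} and the distance oracle of \cite{KMP24} as black boxes. Almost linear bounds are also known for undirected incremental maxflow \cite{BCK24a}, decremental mincost flow \cite{BCK24b}, and partially dynamic shortest paths \cite{Liu25,CLMW26}. Polylogarithmic update time was known in special cases. Incremental cycle detection takes $O(n^2\log n)$ total time \cite{BFGT16}. Approximate incremental maxflow in undirected unit-capacity graphs takes $\Ot(m+nF^*/\eps)$ total time, where $F^*$ is the final flow value \cite{GHRS25}.

\paragraph{Conditional hardness of dynamic algorithms.} As observed in \cite{BLS23,CKL24}, the online matrix-vector conjecture \cite{HKNS15} rules out replacing $\eps^{-1}$ by a smaller power of $\eps^{-1}$ in a bound such as that of Theorem~\ref{thm:maxflow}.

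\section{Overview}
\label{sec:overview}

From now on we call the directed edges of the input \emph{arcs}. The word \emph{edge} is reserved for auxiliary graphs.

\subsection{Challenges and alternative approaches}

Let $\gamma=m^{o(1)}$ bound the update time and the approximation factor of the min-ratio cycle data structure. The IPM of \cite{BLS23} loses powers of $\gamma$ in three places. Every arc is inserted into the data structure, every step reduces the potential by only $\gamma^{-O(1)}$, and every gradient is tracked to accuracy $1/\gamma$. Placing a dynamic spanner in front of the data structure removes none of these losses. The method of \cite{BLL21} avoids them, but it is static and spends $n$ time in each of $\sqrt n$ iterations.

\subsection{Incremental mincost flow outer loop}

For potentials $y\in\R^V$, the \emph{slack} of an arc $a=(u,v)$ is $c_a-(y_v-y_u)$. A circulation is nearly optimal if some $y$ makes the slacks of its residual arcs nearly nonnegative. The saturation algorithm maintains the existence of such a $y$. It may give up on an arc, but only after sending flow comparable to the arc's capacity through it. The outer loop then reinserts that arc with a doubled toll. If the tolls stay small, they extend $y$ to a proof that the threshold is out of reach. If they grow large, the flow that was sent closes a $1/O(\log m)$ fraction of the gap to the threshold.

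\subsection{Certifying many arcs with few edges}

Only a sparse graph $H$ is given to the min-ratio cycle data structure. Its edges have quadratic costs, which we think of as springs, and the derivative of the cost is the edge's \emph{price}. At equilibrium the prices are close to potential differences. A short $u$-$v$ walk in $H$ therefore estimates the slack of the arc $(u,v)$. We keep such walks at $O(\log m)$ scales of accuracy, and an arc moves to a finer scale when its estimate gets small.

\paragraph{Stars.} Suppose many arcs of the same scale form an expander of degree about $D=\gamma^3$. Once each of them carries a little flow, the expander can be replaced in $H$ by a star, and each spoke stands for about $D$ arcs. The inner optimization uses springs that are twice as stiff as the true ones. Whenever the flow on a spoke has moved noticeably, we recenter its spring, and this releases energy $D/\poly\log m$. That pays for reexamining $D$ arcs, however poor the approximation factor of the data structure is.

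\paragraph{Tokens.} Arcs arrive one at a time, so recent arcs need not form a dense graph. We make them dense by grouping their endpoints along trees of heavily weighted arcs, which we call \emph{tokens}. As in the greedy spanner \cite{ADD93}, a token is created only if it closes no short cycle, so each scale has at most $2n$ tokens at a time. Creating a token and dropping it both lower the potential, which bounds the number of changes. This resembles the way cutting plane methods add and drop constraints \cite{AV95}.

\paragraph{Small capacities.} At fine scales an arc may have too little capacity to become a token. Such arcs wait until there are $2nD$ of them, at which point they are dense without any help. So few waiting arcs do little harm to the dual solution.

\subsection{Difficulties towards optimal runtimes}

Tokens must have weight $\gamma^{\Omega(1)}$ so that they change rarely, and there can be $\Theta(n)$ of them. This is the source of the additive term in Theorem~\ref{thm:main}. On a sparse graph one would need to reduce the number of \emph{vertices} seen by the data structure, while still passing it only a $\gamma^{-\Omega(1)}$ fraction of the updates. We do not know how to do this. Removing the additive term would give nearly linear time for static exact maxflow on all graphs, which to our knowledge is open.

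\section{Preliminaries}
\label{sec:prelim}

\paragraph{General notation.} Logarithms are in base $2$, and $(t)_+=\max\{t,0\}$. ``Polynomial'' and ``whp.'' refer to $m$. We count arithmetic operations at unit cost. Costs are bounded by $C$ in absolute value and capacities by $U$. We assume that $m$ is known and large, and that $2\le n\le 2m$. We also assume that no arc is a loop: add two vertices $p,p'$ and an arc $(p',p)$ of cost $0$ and capacity $mU$, and replace each loop by an arc $(p,p')$.

Edges have a fixed orientation and may carry flow of either sign. The incidence matrix satisfies $(\mB y)_e=y_v-y_u$ for $e=(u,v)$, so $\mB^\top f$ is the net inflow. For a walk $P$, we write $g(P)$ for the sum of the prices $g_e$ along $P$, signed by the direction of traversal. We write $\sigma(P)$ for the unsigned sum of the positive numbers $\sigma_e$.

We use the following standard \emph{girth bound}: a multigraph on $t\le n$ vertices with no cycle of length at most $2\log n+1$ has at most $2t$ edges. Otherwise it would have a subgraph of minimum degree three, in which breadth-first search finds a short cycle.

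\paragraph{Dynamic graphs.} In the next two theorems $\gamma_0=\exp(O(\log^{167/168}m\log\log m))$, and the numbers of vertices and operations are polynomial.

\begin{theorem}[Min-ratio cycle solver \cite{CKL24}]
\label{thm:solver}
Given $N$ vertices and a step size $\eta>0$, a deterministic data structure maintains a graph and a flow on it under the following operations.
\begin{itemize}
\item Insert an edge $e$ with gradient $g_e$, length $\ell_e>0$, and flow zero.
\item Delete an edge and return its flow.
\item \textsc{ApplyCycle}. Either certify that $g^\top\Delta\ge-\sum_e\ell_e|\Delta_e|$ for all circulations $\Delta$, or add to the flow a circulation $\Delta$ with $g^\top\Delta=-\eta$ and $\sum_e\ell_e|\Delta_e|\le\gamma_0\eta$. Then report some edges with their flows, so that the flow on every edge $e$ is within $\gamma_0\eta/\ell_e$ of its value when $e$ was last reported or inserted.
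\end{itemize}
If $\eta^{\pm1}$, $\ell_e^{\pm1}$, and $|g_e|$ are polynomially bounded, then $t$ operations take $(N+t)\gamma_0$ time, and $t$ calls to \textsc{ApplyCycle} report at most $t\gamma_0$ edges.
\end{theorem}

This is the solver of \cite{CKL24}, restated in \cite[Definition 2.1]{Liu25}, with quality $1/\gamma_0$ and accuracy $\gamma_0\eta$. We have phrased updates as deletions and insertions. The underlying cycle data structure is fully dynamic, and the flow is stored in dynamic trees with $m^{o(1)}$ copies of each edge, from which a deletion reads it.

\begin{theorem}[Dynamic shortest paths \cite{KMP24}]
\label{thm:apsp}
For some $h=\exp(O(\log^{6/7}m\log\log m))$, a deterministic data structure maintains an initially empty unweighted undirected graph on $V$ under edge insertions and deletions. On a query $(u,v)$ it either returns a $u$-$v$ path with at most $h$ edges or certifies that the distance exceeds $2\log n$. Any $t$ operations take $(n+t)\gamma_0$ time.
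\end{theorem}

\paragraph{Decompositions and rounding.}

\begin{theorem}[Expander decomposition \cite{SW19}]
\label{thm:expander}
For some $\varphi=1/O(\log^3m)$, the vertices of a multigraph with $N\le\poly(m)$ edges can be partitioned in $\Ot(N)$ time, with success probability $1-1/\poly(N)$, as follows. At most $N/2$ edges join different clusters. For every cluster $Q$ and every $S\subseteq Q$, at least $\varphi\min\{\mathrm{vol}(S),\mathrm{vol}(Q\setminus S)\}$ edges join $S$ to $Q\setminus S$. Here $\mathrm{vol}$ is the sum of the degrees in the whole graph.
\end{theorem}

\begin{theorem}[Padded decomposition \cite{MPX13}]
\label{thm:mpx}
Given $h'\ge1$ and an unweighted graph of size $N\le\poly(m)$, a random partition with the following properties can be computed in $\Ot(N)$ time. Whp.\ every cluster comes with a spanning tree of depth $O(h'\log m)$. Each ball of radius $h'$ lies inside one cluster with probability at least $3/4$.
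\end{theorem}

\begin{lemma}[Rounding]
\label{lem:round}
Let $0\le x\le r$ be a flow on $O(m)$ arcs, where $r$ is integral and $\|\mB^\top x\|_1\le\zeta<1/(2n)$. In $\Ot(m)$ time one can find an integral circulation $0\le x'\le r$ with $c^\top x'\le c^\top x+nC\zeta$.
\end{lemma}
\begin{proof}
Using dynamic trees \cite{ST83,KP15}, cancel cycles of fractional arcs, in the direction that does not increase the cost, until the fractional arcs form a forest. Each of them is now the only fractional arc in some cut, so its flow is within $\zeta$ of an integer. Round it to that integer. The net inflow at each vertex is then an integer of absolute value less than $1$.
\end{proof}

Throughout, $\gamma=\exp(\Theta(\log^{167/168}m\log\log m))$ is an integer that is large enough for Lemmas~\ref{lem:oracle} and~\ref{lem:cover}. It exceeds every fixed power of $\log m$.

\section{Incremental mincost flow outer loop}
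\label{sec:outer}

This section derives our results from the following theorem, which is proved in Section~\ref{sec:sat}.

\begin{theorem}[Saturation]
\label{thm:sat}
Let $m+n\gamma^{12}\le M\le m^2$ and $\zeta\ge1/\poly(m)$. There is a number $K$ with $M\le K=O(M\log m)$ and a randomized algorithm with the following behavior. It receives up to $M$ arcs on $V$, one at a time, with real costs $|c_a|\le\poly(m)$ and capacities $1\le r_a\le\poly(m)$. After each insertion it may permanently \emph{retire} some arcs, and then it either \emph{rests} or \emph{halts}. When it halts, or is stopped while resting, it outputs a flow $x$ and ends. The following hold whp.\ against an adaptive adversary.
\begin{enumerate}
\item Whenever it rests, some $y\in\R^V$ satisfies $\sum_{a\text{ not retired}}r_a\,((\mB y)_a-c_a)_+\le M$.
\item The output satisfies $0\le x\le18r$ and $\|\mB^\top x\|_1\le\zeta$, and $x_a\ge r_a/2$ for every retired arc. Moreover $c^\top x\le K$, and $c^\top x\le-K$ if the algorithm halted.
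\item The total time is $\Ot(M)$.
\end{enumerate}
\end{theorem}

We take $M=\lceil6m\log m\rceil+n\gamma^{12}$, $Q=54\log m$, and $\zeta=1/(20QnC)$. We keep a feasible integral circulation $f$, initially zero, and improve it in phases for as long as the gap $\Lambda=c^\top f-F$ is positive. The exponentially growing tolls below are the usual ones from online routing and multiplicative weights \cite{AAP93,GK07}.

\begin{algo}[One phase]
\label{alg:phase}
Let $\mu=\Lambda/(10K)$. For a residual arc $a$ of $f$ with cost $c_a$ and residual capacity $r_a\ge1$, let $a_0,a_1,\dots$ be copies of $a$, where $a_i$ has capacity $r_a$ and cost $c_a/\mu+(2^i-1)/r_a$.

Start the saturation algorithm and feed it copies from a queue. The copy $a_0$ is enqueued at the start of the phase, or when the adversary inserts $a$. The copy $a_{i+1}$ is enqueued when $a_i$ is retired. Let $i(a)$ be the number of retired copies of $a$, and let $T=\sum_a(2^{i(a)}-1)$. Whenever the saturation algorithm rests, do the following.
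\begin{itemize}
\item If $T>5K$, stop it.
\item Otherwise, if the queue is not empty, insert the next copy.
\item Otherwise, answer ``no'' and wait for the adversary.
\end{itemize}
The phase ends when the saturation algorithm outputs a flow.
\end{algo}

A copy $a_i$ is inserted only if $2^i-1\le5K$. Hence at most $3\log m$ copies of each residual arc are inserted, and at most $M$ copies in total. Their costs are polynomially bounded because $\Lambda\ge1$.

\begin{lemma}
\label{lem:no}
Every answer ``no'' is correct.
\end{lemma}
\begin{proof}
When this answer is given, the copy $a_{i(a)}$ of every residual arc is present and not retired. The vector $y$ from Theorem~\ref{thm:sat} therefore satisfies
\[
\sum_ar_a\big((\mB y)_a-c_a/\mu\big)_+\le M+T\le6K .
\]
Every residual circulation $0\le x'\le r$ thus has $c^\top x'/\mu=\sum_a(c_a/\mu-(\mB y)_a)x'_a\ge-6K$. So every feasible circulation costs at least $c^\top f-0.6\Lambda>F$.
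\end{proof}

\begin{lemma}
\label{lem:phase}
At the end of a phase, the cost of $f$ can be lowered by at least $\Lambda/(20Q)$ in $\Ot(M)$ time, keeping $f$ feasible and integral.
\end{lemma}
\begin{proof}
Let $x$ be the output and let $\bar x_a=\sum_ix_{a_i}$, so that $0\le\bar x\le Qr$. If the saturation algorithm halted, then $c^\top\bar x/\mu\le-K$, because the tolls are nonnegative. If it was stopped, then each retired copy carries at least $r_a/2$, and
\[
c^\top\bar x/\mu\le K-\frac12\sum_a\sum_{i<i(a)}(2^i-1)=K-\frac12\Big(T-\sum_ai(a)\Big)\le K-\frac{5K-M}{2}\le-K .
\]
In both cases $\bar x/Q$ costs at most $-\Lambda/(10Q)$. Round it by Lemma~\ref{lem:round} and add the result to $f$. Rounding loses at most $nC\zeta\le\Lambda/(20Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $F<-mCU$, the answer is always ``no''. Otherwise run phases until the integer $\Lambda$ is at most $0$, then return $f$ and answer ``yes'' from then on. The answers are correct by Lemma~\ref{lem:no}. By Lemma~\ref{lem:phase} there are $O(\log^2m)$ phases, and each takes $\Ot(M)=\Ot(m+n\gamma^{12})$ time. Finally, $n\cdot m^{o(1)}$ is $n^{1+o(1)}$ if $m\le n^2$, and is $O(m)$ otherwise.
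\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maxflow} and Corollary~\ref{cor:static}]
For maxflow we use the reduction of \cite{BLS23}. Give all arcs cost $0$, and add an arc $(t,s)$ with cost $-1$ and capacity $mU$. If the current flow has value $\nu$, run Theorem~\ref{thm:main} with $F=-\lfloor(1+\eps)\nu\rfloor-1$. While the answer is ``no'', the current flow is $(1-\eps)$-approximate. When it becomes ``yes'', adopt the returned flow and restart. There are $O(\eps^{-1}\log m)$ restarts.

For the static problem, encode the demands by a super source, a super sink, and a return arc of sufficiently negative cost. Then binary search over $F$.
\end{proof}

\section{Incremental mincost flow data structures}
\label{sec:ds}

This section builds the three tools used by the saturation algorithm. All sizes and numbers of operations are polynomial.

\subsection{Relaxing a system of springs}

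The first tool is our only use of min-ratio cycles.

\begin{lemma}[Relaxation oracle]
\label{lem:oracle}
Let $H$ be a graph on $N$ vertices. Each edge has a \emph{price} $g_e$, a \emph{hidden flow} $\phi_e$, and fixed parameters $\delta_e,\sigma_e>0$ with $\sigma_e\delta_e\ge\gamma^2$. Let $k_e=\sigma_e/\delta_e$, and assume that $|g_e|$, $|\phi_e|$, $\delta_e^{\pm1}$, and $\sigma_e^{\pm1}$ are polynomially bounded. There is a deterministic data structure in which the user may insert and delete edges, change prices, read and overwrite hidden flows, and call \textsc{Relax}. A call to \textsc{Relax} does one of the following.
\begin{enumerate}
\item[(a)] It returns an edge with $|\phi_e|\ge\delta_e$ and changes nothing.
\item[(b)] It adds a circulation to $\phi$ that lowers $\sum_e(g_e\phi_e+k_e\phi_e^2)$ by at least $\gamma$.
\item[(c)] It declares \emph{equilibrium}: some $y$ satisfies $|g_e-(\mB y)_e|\le4\sigma_e$ for all $e$.
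\end{enumerate}
After (b) or (c), $|\phi_e|\le2\delta_e$ for all $e$. Any $t$ operations take $(N+t)\gamma$ time.
\end{lemma}
\begin{proof}
Let $q=\gamma^2$ and $\kappa=1/\gamma_0$. Run Theorem~\ref{thm:solver} with $\eta=\kappa^2q/8$ and lengths $\sigma_e$, and store $\phi_e$ as an offset plus the solver's flow. Let $\tilde\phi_e$ be the value of $\phi_e$ when $e$ was last reported or accessed by the user. Then $|\phi_e-\tilde\phi_e|\le\kappa q/(8\sigma_e)\le\kappa\delta_e/8$. Give the solver the gradient $\tilde g_e=g_e+2k_e\tilde\phi_e$, which is within $\kappa\sigma_e/4$ of the true derivative $g_e+2k_e\phi_e$. Each access or report is handled by deleting and reinserting the edge.

If some edge has $|\tilde\phi_e|\ge3\delta_e/2$, \textsc{Relax} returns it. Otherwise it calls \textsc{ApplyCycle}. If a circulation $\Delta$ is added, then $\sum_e\sigma_e|\Delta_e|\le\kappa q/8$. In particular $|\Delta_e|\le\delta_e/8$, so $|\phi_e|\le2\delta_e$ afterwards. Since $k_e\Delta_e^2\le(\sigma_e\Delta_e)^2/q$, the objective changes by at most
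\[
-\frac{\kappa^2q}{8}+\frac\kappa4\cdot\frac{\kappa q}{8}+\frac1q\Big(\frac{\kappa q}{8}\Big)^2\le-\frac{\kappa^2q}{16}.
\]
If no circulation is added, there is no negative cycle when $e$ has length $\sigma_e+\tilde g_e$ forwards and $\sigma_e-\tilde g_e$ backwards. Shortest path potentials then give $|\tilde g_e-(\mB y)_e|\le\sigma_e$, and we have $|\tilde g_e-g_e|\le3\sigma_e$. The lemma follows once $\gamma$ is a large enough multiple of $\gamma_0^2$.
\end{proof}

\subsection{Covering nearby pairs by shallow trees}

The second tool represents short paths in a dynamic graph by $O(\log m)$ pieces that can be found in polylogarithmic time. The construction is a hierarchy of periodically rebuilt low-diameter decompositions, in the spirit of \cite{FG19}. The analysis projects paths onto terminals, as the dynamic spanner of \cite{CKL22} does.

\begin{lemma}[Shallow cover]
\label{lem:cover}
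Let $Z$ be an initially empty undirected graph on $V$ undergoing edge insertions and deletions. Whp.\ against an adaptive adversary, one can maintain a rooted forest $\cT$ of depth $O(\log m)$, whose nodes are labeled by vertices and are never deleted, such that the following hold.
\begin{enumerate}
\item Each edge of $\cT$, called a \emph{link}, carries a fixed simple path of $Z$ with at most $\gamma$ edges between the labels of its two nodes. Each edge of $Z$ lies on at most $\gamma$ links.
\item $\textsc{Query}(u,v)$ may change $\cT$. It then either returns nodes labeled $u$ and $v$ in a common tree, or \emph{fails}. It fails only if $\mathrm{dist}_Z(u,v)>2\log n$.
\item Over $t$ updates to $Z$, at most $\gamma(n+t)$ links are created or destroyed. The time is $\gamma(n+t)$, plus $\gamma$ per failed query and $\Ot(1)$ per successful query.
\end{enumerate}
\end{lemma}
\begin{proof}
Run Theorem~\ref{thm:apsp} on $Z$. Let $I=\lceil\log^{1/14}m\rceil$, $\beta=\Theta(\log m)$, $h'=\lceil2\log n\rceil h^2$, and $\tau=\lceil m^{c/I}\rceil$ for a large constant $c$.

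\paragraph{Construction.} Take a complete $\beta$-ary tree of \emph{indices}, with its root at level $I$ and its leaves at level $0$. Each index $\alpha$ stores a forest $F_\alpha\subseteq Z$ on $V$ that contains the forest of its parent. The forest of the root is empty. An edge deleted from $Z$ is deleted from all forests. We measure time in \emph{misses}, defined below: a level-$i$ \emph{epoch} ends after every $\tau^i$-th miss.

When a level-$i$ epoch begins, we rebuild the forests of level $i$, treating higher levels first. Let $Y$ consist of the surviving edges of the paths recorded in the current level-$(i+1)$ epoch. For each index $\alpha$ of level $i+1$ and each child $\alpha'$, apply Theorem~\ref{thm:mpx} independently to the graph $Y/F_\alpha$, in which the components of $F_\alpha$ are contracted. Let $F_{\alpha'}$ be $F_\alpha$ together with the cluster trees. Call a vertex \emph{padded} for $\alpha'$ if, at this moment, the ball of radius $h'$ around its component lies in one cluster. By a Chernoff bound, whp.\ every vertex is padded for more than half of the children. We store this information with the components of $F_\alpha$ that $Y$ touches, and copy it when they split. All other vertices are padded for every child.

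A query $(u,v)$ descends from the root, always moving to a child for which both $u$ and $v$ are padded. This takes $\Ot(1)$ time with dynamic trees. The query succeeds if the forest at the leaf connects $u$ and $v$. Otherwise we ask Theorem~\ref{thm:apsp} for a path, and fail if none is returned. If a path is returned, we count a miss, record the path, perform the rebuilds that are due, and repeat the query.

\paragraph{Counting misses.} Fix an index $\alpha$ of level $i$, a level-$i$ epoch (or a prefix of one) with $d$ deletions, and a set $S$ of components of $F_\alpha$ at the start of the epoch. Consider the misses of this epoch that descend through $\alpha$ and have both endpoints in $\bigcup S$. We claim that there are at most $(16\beta)^i(|S|+d)$ of them. For $i=0$ there is at most one, and there is none if $S$ is empty.

Let $i\ge1$. During the epoch $F_\alpha$ only loses edges. A \emph{terminal} is a component of $F_\alpha$ at the end of the epoch that lies in $\bigcup S$ or contains an endpoint of one of the $d$ deleted edges. There are at most $|S|+2d$ terminals. Cut the path of each miss under consideration at every vertex that lies in a terminal. This gives at most $h$ segments per path, each running between terminals. A segment either is a single edge that is deleted later in the epoch, or survives the epoch.

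Go through the segments in chronological order. \emph{Select} a segment of the first kind when it first appears. Select a surviving segment if its terminals are not already joined by at most $2\log n$ selected surviving segments. By the girth bound, at most $2(|S|+2d)+d$ segments are selected.

Consider a miss $(u,v)$ in the $p$-th level-$(i-1)$ subepoch that descends through the child $\alpha'$. Suppose this subepoch has $x_p$ selections and $d_p$ deletions. Replace each unselected segment of the path by selected ones. With the terminals contracted, this gives a $u$-$v$ walk with at most $h'$ edges, all present at the time of the miss. Its segments that were selected before the subepoch were in $Y$ when $F_{\alpha'}$ was built. Since $u$ and $v$ are padded, there are two cases.
\begin{itemize}
\item All segments of the walk were selected before the subepoch. Then $u$ and $v$ were in one component of $F_{\alpha'}$ when it was built. They are now disconnected, so this component lost an edge during the subepoch.
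\item Some segment was selected during the subepoch. When $F_{\alpha'}$ was built, $u$ was in the same component as an endpoint of the first such segment, and $v$ was in the same component as an endpoint of the last one.
\end{itemize}
So the endpoints of these misses lie in at most $2x_p+d_p$ initial components of $F_{\alpha'}$. By induction, the number of misses is at most
\[
\beta\sum_p(16\beta)^{i-1}(2x_p+2d_p)\le\beta(16\beta)^{i-1}(4|S|+12d),
\]
which proves the claim. At the root it gives at most $(16\beta)^I(n+t)$ misses. For large $c$ this is less than $\tau^I$, so the epoch of the root never ends.

\paragraph{Time and diameter.} A rebuild at level $i$ takes amortized time $\Ot(\beta^Ih\tau^{i+1})$, including the changes to all descendant forests. It happens once per $\tau^i$ misses. A deletion takes $\Ot(\beta^I)$ time in the forests. Each level multiplies the number of vertices on a longest tree path by $O(h'\log m)$, so all trees have diameter $O(h'\log m)^I$. This diameter, $\tau$, and $(16\beta)^I$ are all $\exp(O(\log^{13/14}m\log\log m))$.

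\paragraph{The shallow forest.} Store the Euler tour of each tree of each leaf forest in a balanced search tree \cite{HK99}, and let $\cT$ be the disjoint union of these search trees. A node is a visit of the tour and is labeled by the visited vertex. Discarded visits remain as isolated nodes. A link carries the forest path between its labels, which cannot change while the link exists. Each forest update changes $\Ot(1)$ links. A forest edge splits its tour into two cyclic intervals, and it lies only on links that join one interval to the other. There are $O(\log m)$ such links in each leaf forest, because at each depth at most one link spans a given gap in the tour. All the claimed bounds follow for large enough $\gamma$.

Each random partition is drawn after its input is fixed, and we only use properties that it has at that moment. So the adversary's knowledge does not matter.
\end{proof}

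\subsection{Grouping arcs into expanders}

The third tool is static. A \emph{record} is an object with two \emph{ends}, a tail and a head, each located at a node of a forest. It is \emph{crossing} if its ends are in different trees.

\begin{lemma}[Gadgets]
\label{lem:gadget}
There is $\lambda=\Ot(1)$ with the following property. Let $X$ be a set of records in a rooted forest of depth $O(\log m)$, and let $D=\gamma^3$. In $\Ot(|X|)$ time, whp., one can discard some records and partition the others into \emph{gadgets}. At most $D$ records are discarded per tree that holds an end of a crossing record.

Each gadget has a set of \emph{groups}, and each group has a \emph{representative} node. Each end of a record of the gadget is assigned to a group whose representative is in the same tree. The tree path between the end and the representative is the \emph{tether} of the end. Moreover:
\begin{enumerate}
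\item Each group has fewer than $2D$ ends, and each edge of the forest lies on at most $4\lambda D$ tethers in total.
\item The gadgets with more than one group have at most $4|X|/D$ groups in total.
\item View a gadget as a multigraph on its groups, with one edge per record. There is a linear map $\mR$ such that, for every $d\perp\mathbf 1$, the flow $\mR d$ has net inflow $d$ and $\|\mR d\|_\infty\le\lambda\|d\|_\infty/D$. Both $\mR$ and $\mR^\top$ can be applied in $\Ot(1)$ time per record.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in rounds on the remaining records. While some tree holds fewer than $D$ ends, including an end of a crossing record, discard the crossing records with an end in that tree. Over all rounds this happens at most once per tree.

Next, sort the ends in each tree in preorder, by comparing root paths, and cut the list into groups of consecutive ends with sizes in $[D,2D)$. A tree with fewer than $D$ ends forms one group, whose records are all loops in the multigraph on the groups. We make such a group a cluster by itself. Apply Theorem~\ref{thm:expander} to the multigraph on the other groups. Each cluster, with the records inside it, is a gadget. The representative of a group is the node of any of its ends. Records between clusters go to the next round.

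Each round halves the number of records, which gives item 2 and bounds the number of rounds by $O(\log m)$. The ends below a forest edge form an interval of the sorted list. A tether uses this edge only if its group straddles a boundary of the interval, and at most two groups per round do so. This gives item 1.

For item 3, take $\mR=0$ if there is only one group. Otherwise all degrees are $\Theta(D)$ and less than $2D$. By Cheeger's inequality, the Laplacian $\mathcal L$ of the gadget has its eigenvalues on $\mathbf 1^\perp$ in $[\Omega(\varphi^2D),4D]$. Let $\mP=\mathbf I-\mathcal L/(4D)$. For some $t^*=O(\varphi^{-2}\log m)$, the norm of $\mP^{t^*}$ on $\mathbf 1^\perp$ is an arbitrarily small inverse polynomial. This is the only consequence of expansion that we use. It can be tested by power iteration, so repeating the decomposition makes it hold whp.\ in $m$ even when $|X|$ is small.

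For $d\perp\mathbf 1$, the flow $\frac1{4D}\mB\sum_{t<t^*}\mP^td$ has net inflow $d-\mP^{t^*}d$. Its entries are at most $t^*\|d\|_\infty/(2D)$ in absolute value, because $\mP$ is stochastic. Route the remainder $\mP^{t^*}d$ from the root of a fixed spanning tree, which adds at most $\|\mP^{t^*}d\|_1\le\|d\|_\infty/D$ to each edge. This defines $\mR$.
\end{proof}

Routing on an expander by diffusion or electrical flow is standard; see \cite{KLOS14}. So is replacing an expander by a star, as we do next; see \cite{GRST21}.

\section{Incremental saturation algorithm}
\label{sec:sat}

This section proves Theorem~\ref{thm:sat}. We condition on the success of Lemmas~\ref{lem:cover} and~\ref{lem:gadget}. The rest of the argument is deterministic and holds for every sequence of insertions.

\subsection{Data structure definitions}

\paragraph{Parameters.} Enlarge $\lambda=\Ot(1)$ so that it is at least $4\log m$ and at least the depth in Lemma~\ref{lem:cover}. Set
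\[
\theta=\frac1{400\lambda^2},\qquad D=\gamma^3,\qquad A=1000\gamma^6,\qquad W=\gamma^8 .
\]
For a large polynomial $s_0$ and each \emph{scale} $j=0,\dots,J$, let
\[
s_j=2^{-j}s_0,\qquad\rho_j=1/s_j,\qquad\pi_j=4\lambda^2\rho_j .
\]
At scale $j$, slacks are measured in units of $s_j$ and flows in units of $\rho_j$. We choose $J=O(\log m)$ so that $\pi_J$ is at least the bound on the capacities, and we set $K=MJ$. A scale $j\ge1$ is \emph{coarse} for an arc $a$ if $W\rho_j\le r_a$, and \emph{fine} otherwise.

\paragraph{The graph $H$.} We run Lemma~\ref{lem:oracle} on a graph $H$ with three kinds of edges. An \emph{anchor} has scale $0$ and joins one fixed extra vertex to a vertex of $V$. A \emph{token} has a scale $j\ge1$ and is a copy of an arc $a$. A \emph{spoke} has a scale $j\ge1$ and goes from the center of a star to a vertex of $V$. Besides its hidden flow $\phi_e$, each edge has a \emph{published flow} $f_e$, a \emph{base cost} $b_e$, and a \emph{spring} $\omega_e$:
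\[
\begin{array}{l|ccccc}
 &\delta_e&\sigma_e&k_e&b_e&\omega_e(f)\\\hline
\text{anchor}&\gamma^6\rho_0&s_0/\gamma^2&s_0^2/W&0&k_ef^2/2\\
\text{token}&\gamma^6\rho_j&s_j/\gamma^2&s_j^2/W&c_a&k_ef^2/2-s_jf+A/2\\
\text{spoke}&\theta D\rho_j/100&\theta s_j/100&s_j^2/D&\text{see \textsc{Build}}&k_ef^2/2
\end{array}
\]
The price of an edge is $g_e=b_e+\omega_e'(f_e)$. New edges have no flow unless stated otherwise.

A token is \emph{out of range} if $f_e\notin(10\delta_e,2W\rho_j)$, and a spoke is out of range if $|f_e|\ge D\rho_j$. Such edges are \emph{released}. A released edge leaves $H$ but keeps its flow $f_e$. It has $\phi_e=0$ and $\omega_e\equiv0$, so its price is $b_e$.

\paragraph{Links.} The unreleased tokens of scale $j$ form a graph $Z_j$, for which Lemma~\ref{lem:cover} maintains a forest $\cT_j$. We call its links \emph{forest links}. Each anchor and each spoke is also regarded as a link, whose path is that single edge.

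A link $L$ stores its price $g(L)$ and a \emph{pending flow} $z_L$. To \emph{flush} $L$ is to move $z_L$ onto the edges of its path. The flow is added to $\phi_e$, or to $f_e$ if $e$ has been released. A link is flushed when it is destroyed. In addition, at the end of each procedure below we flush every link of scale $j$ with $|z_L|\ge\gamma^2\rho_j$, and every destroyed link that has received flow.

Each arc has a flow $x_a$ and a \emph{credit}, both initially zero. All procedures preserve the invariant that $x$, $f+\phi$, and the pending flows together form a circulation.

\paragraph{Certificates.} Each pair $(a,j)$ with $1\le j\le J$ is \emph{off}, \emph{waiting}, or \emph{on}, and is initially off. The pair $(a,0)$ is always on. If $(a,j)$ is on, it has a \emph{certificate}. This is a walk $P$ from the tail of $a$ to its head, made of links of scale $j$. At scale $0$ it consists of two anchors. We create a new anchor at a vertex whenever the last one is used by $D$ arcs. At the other scales it consists of at most $4\lambda$ forest links and at most two spokes. In all cases
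\begin{equation}
\label{eq:sigma}
\sigma(P)\le4\lambda\gamma\cdot s_j/\gamma^2+2\theta s_j/100\le\theta s_j/10 .
\end{equation}
So at equilibrium, the potentials $y$ of Lemma~\ref{lem:oracle} satisfy
\begin{equation}
\label{eq:est}
|g(P)-(\mB y)_a|\le0.4\,\theta s_j .
\end{equation}
When a link is destroyed, all pairs whose certificates use it are switched off. The one exception is in \textsc{Dissolve} below.

For an arc $a$ that is not retired, let $j(a)$ be the smallest $j$ such that $(a,j)$ is not on. Let $\est(a)=c_a-g(P)$, where $P$ is the certificate at scale $j(a)-1$. With $j=j(a)$, the arc is \emph{unsettled} if
\[
(a,j)\text{ is off and }\est(a)<\theta s_{j-1},\qquad\text{or}\qquad(a,j)\text{ is waiting and }\est(a)<-s_j .
\]
Each edge keeps a list of its links, and each link keeps a list of its certificates. When a price changes, we use these lists to update the link prices, the estimates, and the set of unsettled arcs.

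\subsection{The algorithm}

A new record is created each time a pair leaves the state off. Switching off a record means switching off its pair. A gadget keeps all its records for routing purposes, including those that have been switched off.

\begin{description}
\item[$\textsc{Publish}(e)$.] Set $f_e\leftarrow f_e+\phi_e$ and $\phi_e\leftarrow0$.

\item[$\textsc{Release}(e)$.] Flush the links through $e$, add $\phi_e$ to $f_e$, and remove $e$ from $H$. If $e$ is a token, add $f_e$ to the credit of its arc and delete $e$ from $Z_j$. If $e$ is a spoke, destroy its link.

\item[$\textsc{Push}(a,j)$.] Add $\pi_j$ to $x_a$ and to the credit of $a$. Send $\pi_j$ backwards along the certificate of $(a,j-1)$, as pending flow.

\item[$\textsc{Build}(X,\cT)$.] Apply Lemma~\ref{lem:gadget} to a set $X$ of records of one scale. For a record of an arc $a$, its \emph{extended arc} is the walk that goes from the representative of its tail group along the tether, then along $a$, and then along the other tether to the representative of its head group. Let $\hat c_a$ be $c_a$ plus the current prices of the two tethers, in this direction.

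For each gadget with more than one group, create a new center, and for each group $p$ create a spoke from the center to the label of the representative of $p$. Its base cost is $(\mR^\top\hat c)_p$. All records that were not discarded are now on. The certificate of a record consists of its two tethers, joined by the two spokes if its groups differ.

\item[$\textsc{Dissolve}$.] This is applied to a set of gadgets, and it switches nothing off. For each gadget, release its remaining spokes, and let $d$ be the vector of flows on all its spokes. Then $d\perp\mathbf 1$, by conservation at the center. Erase the spokes and the gadget, and send $(\mR d)_a$ along each extended arc. This changes $x_a$ and the pending flows on the tethers.

\item[$\textsc{Merge}(a,j)$.] The records for which $j$ is coarse are kept in \emph{batches}, following the logarithmic method \cite{BS80}. Suppose this is the $t$-th call at scale $j$, and let $2^\ell$ be the largest power of two dividing $t$. Let $X$ consist of the new record of $(a,j)$ and the records in the batches of ranks $0,\dots,\ell-1$ that have not been switched off. Dissolve the gadgets of these batches. The gadgets made by $\textsc{Build}(X,\cT_j)$ form the batch of rank $\ell$. Switch off the discarded records.

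\item[$\textsc{Place}(a,i,P)$.] Here $P$ is a simple path of anchors or tokens of scale $i-1$ from the tail of $a$ to its head. Let $t\le A\rho_i$ be the largest amount that can be sent backwards along $P$ while every token on $P$ keeps $f_e\ge10\delta_e$. Send it, by changing the published flows. If $t=A\rho_i$, create a token for $a$ at scale $i$ with published flow $t$. Otherwise the placement is \emph{aborted}: add $t$ to $x_a$ and to the credit of $a$. In this case some token on $P$ is now out of range.
\end{description}

We keep a counter $\prog$. It gains $\gamma$ for each outcome (b) of \textsc{Relax}, $\sigma_e\delta_e/4$ for each $\textsc{Publish}(e)$, $1/20$ for each \textsc{Push}, and $A/4$ for each token that the following loop creates or releases.

\begin{algo}[Saturation]
\label{alg:sat}
When an arc is inserted, give it a certificate at scale $0$. Then repeat the following iteration.
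\begin{enumerate}
\item If $\prog\ge2K$, halt.
\item If the last operation on the oracle was not a declaration of equilibrium, call \textsc{Relax}. If it returns an edge $e$, call $\textsc{Publish}(e)$.
\item Otherwise, if no arc is unsettled, rest until the next insertion.
\item Otherwise, take an unsettled arc $a=(u,v)$ and let $j=j(a)$.
\begin{enumerate}
\item If $(a,j)$ is waiting, call $\textsc{Push}(a,j)$.
\item If $(a,j)$ is off and $j$ is fine for $a$, call $\textsc{Push}(a,j)$ and make $(a,j)$ waiting. If $2nD$ pairs are now waiting at scale $j$, call \textsc{Build} on their records, with the edgeless forest on $V$. The at most $nD$ discarded records keep waiting.
\item If $(a,j)$ is off and $j$ is coarse for $a$, call $\textsc{Query}(u,v)$ at scales $1,\dots,j$ in order, until one fails.
\begin{itemize}
\item If the queries destroyed a link, do nothing more in this step.
\item Otherwise, if the query at scale $i$ failed, call $\textsc{Place}(a,i,P)$. For $i=1$, $P$ is the certificate at scale $0$. For $i>1$, take the path in $\cT_{i-1}$ between the returned nodes, expand it into tokens, and shorten it to a simple path $P$.
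\item Otherwise, call $\textsc{Push}(a,j)$ and $\textsc{Merge}(a,j)$. The ends of the new record are located at the nodes returned at scale $j$.
\end{itemize}
\end{enumerate}
\item Release every edge that is out of range. Retire every arc $a$ whose credit is at least $r_a$.
\end{enumerate}
To produce the output, dissolve all gadgets, flush all links, and release all edges, without updating the forests or the states of pairs. Then add to each $x_a$ the flows $f_e$ of all tokens ever created for $a$.
\end{algo}

An arc that is on at a scale $j\ge1$ has credit at least $\pi_j$. Hence every arc that is not retired has $j(a)\le J$ and $\pi_{j(a)}\le2r_a$; for $j(a)=1$ this holds because $s_0$ is large. One iteration adds at most $O(\lambda\gamma A)\le K$ to the counter, so $\prog\le3K$ at all times. In particular there are at most $60K$ pushes, and so at most $\lambda$ ranks. Each record therefore belongs to at most $\lambda$ gadgets over its life, and each forest link lies on at most $4\lambda^2D$ tethers at a time.

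\subsection{Bounding the flows}

For an undissolved gadget $\cG$ of scale $j$, let $w_\cG(e)$ be $2\lambda\rho_j$ times the number of occurrences of the edge $e$ on the tethers of $\cG$. Define
\[
\load(e)=\sum_{L\ni e}|z_L|+\sum_\cG w_\cG(e).
\]
By item 3 of the next lemma, this bounds the flow that is destined for $e$ but has not reached it yet.

\begin{lemma}[Ranges]
\label{lem:ranges}
The following hold for edges and gadgets of scale $j$.
\begin{enumerate}
\item Between procedures, $\load(e)\le\delta_e/10$.
\item At all times, $|\phi_e|\le3\delta_e$.
\item In \textsc{Dissolve}, $\|d\|_\infty\le2D\rho_j$, and hence $\|\mR d\|_\infty\le2\lambda\rho_j$.
\item Just after its release, a token has $4\delta_e\le f_e\le3W\rho_j$.
\item The graph $Z_j$ has at most $2n$ edges and no parallel edges.
\end{enumerate}
\end{lemma}
\begin{proof}
An anchor or a spoke lies on one link and on no tether, so its load is at most $\gamma^2\rho_j$. A token lies on at most $\gamma$ links now, and it lay on at most $\gamma$ links when each of the at most $\lambda$ current batches was built. Its load is therefore at most
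\[
\gamma\cdot\gamma^2\rho_j+\lambda\cdot\gamma\cdot4\lambda D\cdot2\lambda\rho_j\le\gamma^5\rho_j .
\]
This proves item 1.

We prove items 2 and 3 together, by induction on time. After outcome (b) or (c) of \textsc{Relax} we have $|\phi_e|\le2\delta_e$. Until the next such outcome, $|\phi_e|$ can grow only through flushes. The first flush into $\phi_e$ is an operation on the oracle, so step 4 is not entered again before the next equilibrium. Hence the flushed flow comes from what was pending at the start of that iteration, from gadgets dissolved in that iteration, and from at most one push. The first two sources contribute at most $\load(e)$. The push contributes at most $(4\lambda+2)\cdot2\pi_j\le\delta_e/10$. This gives item 2.

A spoke in range has $|f_e|<D\rho_j$. One \textsc{Publish} and the release add at most $6\delta_e$ to $|f_e|$, and nothing is added later because tethers contain no spokes. This gives item 3.

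For item 4, a token is in range at the start of every iteration. \textsc{Publish} changes $f_e$ by at most $3\delta_e$. \textsc{Place} keeps $f_e\ge10\delta_e$ and adds at most $2A\rho_j$. The release changes $f_e$ by at most $3\delta_e$.

Finally, a token is created only after a failed query, so it closes no cycle of length at most $2\log n+1$ in $Z_j$. Item 5 follows from the girth bound.
\end{proof}

\subsection{Bounding the potential}

Let $g^\cG$ denote the prices at the time the gadget $\cG$ was built. Let $N_{\mathrm{off}}$ be $MJ$ minus the number of pairs $(a,j)$ with $j\ge1$ that are on or waiting. Define
\begin{align*}
\Psi={}&\sum_ac_ax_a+\sum_e\big(b_ef_e+\omega_e(f_e)+g_e\phi_e+k_e\phi_e^2\big)+\sum_L\big(g(L)z_L+6\sigma(L)|z_L|\big)\\
&+\sum_\cG\sum_ew_\cG(e)\,|g_e-g_e^\cG|+\frac{N_{\mathrm{off}}}{10}.
\end{align*}
The sum over $e$ includes released edges, but not erased spokes. The term $6\sigma(L)|z_L|$ pays for a future flush. The sum over $\cG$ pays for the fact that base costs of spokes were computed from old prices. The last term pays for future pushes.

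\begin{lemma}[Potential]
\label{lem:potential}
At the end of every iteration,
\[
\Psi\le MJ/10+nJ\gamma^5-\prog .
\]
The bound still holds if we then dissolve all gadgets and flush all links.
\end{lemma}
\begin{proof}
Initially $\Psi=MJ/10$. Creating an arc, an anchor, a link, or a gadget with its spokes does not change $\Psi$. We use two facts repeatedly. First, changing $g_e$ by $\xi$ changes the sums over $L$ and $\cG$ by at most $|\xi|\load(e)$ in total. Second, $\omega_e''=k_e$ for edges of $H$, so
\begin{equation}
\label{eq:major}
b_ef_e+\omega_e(f_e)+g_e\phi_e+k_e\phi_e^2=b_e(f_e+\phi_e)+\omega_e(f_e+\phi_e)+\tfrac12k_e\phi_e^2 .
\end{equation}

\paragraph{Relaxing, publishing, and flushing.} Outcome (b) of \textsc{Relax} lowers $\Psi$ by at least $\gamma$. In $\textsc{Publish}(e)$ we have $|\phi_e|\ge\delta_e$, and the price changes by $k_e\phi_e$. By \eqref{eq:major}, $\Psi$ changes by at most
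\[
-\tfrac12k_e\phi_e^2+k_e|\phi_e|\delta_e/10\le-\sigma_e\delta_e/4 .
\]
A flush preserves the sum of the linear terms. It raises each $k_e\phi_e^2$ on the path by at most $6\sigma_e|z_L|$, since $|\phi_e|\le3\delta_e$ before and after. So it does not raise $\Psi$.

\paragraph{Releasing.} Let $f'=f_e+\phi_e$ after the initial flushes. By \eqref{eq:major}, removing $e$ from $H$ changes $\Psi$ by at most
\begin{equation}
\label{eq:release}
-\omega_e(f')+|\omega_e'(f_e)|\load(e),
\end{equation}
not counting the pairs that are switched off.

For a spoke the load is now zero, so \eqref{eq:release} is never positive. If the spoke is out of range, then $\omega_e(f')\ge\frac12k_e(D\rho_j-3\delta_e)^2\ge D/3$. This exceeds the cost $2D/10$ of the pairs that it switches off.

For a token we have
\[
\omega_e(f')=\frac A2-s_j\,\frac{f'(2W\rho_j-f')}{2W\rho_j}.
\]
If it is out of range, then $f'\le13\delta_e$ or $f'\ge2W\rho_j-3\delta_e$, so $\omega_e(f')\ge A/2-13\gamma^6$. Also $|\omega_e'(f_e)|\le2s_j$, so the second term of \eqref{eq:release} is at most $\gamma^6$. The change is therefore at most $-0.48A$.

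\paragraph{Dissolving.} Releasing the spokes does not raise $\Psi$. Erasing them removes the term $(\mR^\top\hat c)^\top d=\hat c^\top\mR d$, which is the cost of the new flow under the prices $g^\cG$. The new linear terms are the cost of the same flow under the current prices. By item 3 of Lemma~\ref{lem:ranges}, the difference is at most $\sum_ew_\cG(e)|g_e-g_e^\cG|$, and this term disappears from $\Psi$.

By \eqref{eq:sigma}, the terms $6\sigma(L)|z_L|$ grow by at most $6\cdot(\theta s_j/10)\cdot2\lambda\rho_j=1.2\lambda\theta$ per record. Over the life of a record this is at most $1.2\lambda^2\theta$, which we charge to the push that created it.

\paragraph{Pushing.} By \eqref{eq:sigma} at scale $j-1$, the flow sent by $\textsc{Push}(a,j)$ changes $\Psi$ by at most $\pi_j(\est(a)+0.6\theta s_{j-1})$. If $(a,j)$ is waiting, this is less than $4\lambda^2(-1+1.2\theta)\le-1$. If $(a,j)$ is off, it is at most $12.8\lambda^2\theta$, and $N_{\mathrm{off}}$ drops by one. Including the charge above, the net change is then at most $14\lambda^2\theta-1/10\le-1/20$.

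\paragraph{Placing.} $\textsc{Place}(a,i,P)$ is called at equilibrium, with $i\le j=j(a)$ and $\est(a)<\theta s_{j-1}$. By \eqref{eq:est}, $c_a-(\mB y)_a\le1.4\theta s_{i-1}$. The path $P$ has at most $2\lambda\gamma$ edges, so it satisfies \eqref{eq:sigma} and \eqref{eq:est} at scale $i-1$. Hence $c_a-g(P)\le3.6\theta s_i$.

Sending $t\le A\rho_i$ changes each price on $P$ by $\pm k_et$, and at equilibrium $|\phi_e|+\load(e)\le3\delta_e$. Apart from the spring of a new token, $\Psi$ therefore changes by at most
\[
t\,(c_a-g(P))+\sum_{e\in P}\Big(\tfrac12k_et^2+3\sigma_et\Big)\le3.6\theta A+2\lambda\gamma\cdot\frac{2A^2}{W}+0.6\theta A\le0.01A .
\]
A new token adds $\omega_e(A\rho_i)=A^2/(2W)-A/2\le-0.49A$. An aborted placement is charged to the release that it causes. So each creation or release of a token lowers $\Psi$ by at least $0.47A$.

\paragraph{Destroyed forest links.} It remains to count the pairs that are switched off because a forest changes. A destroyed link lies on at most $4\lambda^2D$ tethers.

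Next consider the records discarded by a \textsc{Merge} of rank $\ell$. The ends of a record were in one tree when it was created. So a tree that holds an end of a crossing record contains a node of a link that was destroyed after that record was created. All records of $X$ were created in the last $2^\ell$ calls at this scale, and for fixed $\ell$ these time windows are disjoint. By Lemma~\ref{lem:gadget}, each destroyed link thus accounts for at most $2D$ discarded records per rank.

In total, a destroyed forest link raises $\Psi$ by at most $(4\lambda^2D+2\lambda D)/10\le\gamma^4$. If tokens have been created or released $t$ times, then at most $\gamma(nJ+t)$ forest links have been destroyed, by Lemma~\ref{lem:cover}. They contribute at most $\gamma^5(nJ+t)$. Since $0.47A-\gamma^5\ge A/4$, every gain of the counter is covered.
\end{proof}

\subsection{Correctness and runtime}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
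We check the three guarantees for Algorithm~\ref{alg:sat}.

\paragraph{The dual solution.} The algorithm rests only at equilibrium. Let $y$ be the potentials of Lemma~\ref{lem:oracle}, let $a$ be an arc that is not retired, and let $j=j(a)$. The arc is not unsettled. If $(a,j)$ is off, then \eqref{eq:est} gives $c_a-(\mB y)_a\ge0.6\theta s_{j-1}>0$. If it is waiting, then $c_a-(\mB y)_a\ge-2s_j$. In this case $j$ is fine for $a$, so $r_a((\mB y)_a-c_a)_+\le2r_as_j<2W$. Fewer than $2nDJ$ pairs are waiting, so the sum is at most $4nDWJ\le n\gamma^{12}\le M$.

\paragraph{The output flow.} Let $t_a$ be the final credit of $a$. It is the sum of its pushes, its aborted placements, and the flows of its tokens when they were released. The output $x_a$ differs from $t_a$ in two ways. First, a record created by a push of $\pi_j$ belongs to at most $\lambda$ gadgets, which change $x_a$ by at most $2\lambda^2\rho_j=\pi_j/2$ in total. Second, a token is released with flow at least $4\delta_e$, and afterwards its flow changes by at most $\load(e)\le\delta_e/10$. Hence
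\[
t_a/2\le x_a\le2t_a .
\]
Retired arcs have $t_a\ge r_a$. For an upper bound, consider the last iteration that $a$ starts with credit below $r_a$. From then on, $a$ gains at most $2r_a$ from one push or aborted placement. It also gains the flow of at most one token per coarse scale, which is at most $\sum_j3W\rho_j\le6r_a$ in total. So $t_a\le9r_a$ and $x_a\le18r_a$.

\paragraph{The cost and the imbalance.} Apply Lemma~\ref{lem:potential} after all gadgets are dissolved and all links are flushed. By \eqref{eq:major}, $\Psi$ is then at least the cost $c^\top x$ of the output plus $\sum_{e\in H}\omega_e(f_e+\phi_e)$. There are at most $2nJ$ tokens in $H$, and each has $\omega_e\ge-W/2$. Writing $f_e$ for the final flow on an anchor, we get
\[
c^\top x+\frac{s_0^2}{2W}\sum_{e\text{ anchor}}f_e^2\;\le\;\frac{MJ}{10}+nJ\gamma^5+nJW-\prog\;\le\;K-\prog .
\]
Thus $c^\top x\le K$, and $c^\top x\le-K$ if the algorithm halted. Since $c^\top x\ge-18\sum_a|c_a|r_a$, the same inequality gives $|f_e|\le\poly(m)/s_0$ for every anchor, with a polynomial that does not depend on $s_0$. The output and the anchor flows form a circulation, so $\|\mB^\top x\|_1\le\zeta$ once $s_0$ is large enough.

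\paragraph{Complexity.} Recall that $\prog\le3K=\Ot(M)$. We charge the work as follows.
\begin{itemize}
\item There are $O(K)$ pushes and records. A record takes part in at most $\lambda$ merges, and a \textsc{Build} in step 4(b) switches on at least half of its records. So the total size of all calls to \textsc{Build} and \textsc{Dissolve} is $\Ot(M)$. There are $\Ot(M/D)$ spokes and centers, and at most $n+2M/D$ anchors. Initializing the oracle and inserting and removing these edges takes $\Ot(n+M/D)\cdot\gamma$ time.

\item A push, or one record in a \textsc{Dissolve}, adds $\Ot(\rho_j)$ pending flow in total to links of a scale $j$. So links reach the flushing threshold $\Ot(M/\gamma^2)$ times. A flush makes $O(\gamma)$ operations on the oracle and takes $O(\gamma^2)$ time.

\item Outcome (b) of \textsc{Relax} takes amortized time $\gamma$ and gains $\gamma$. Outcome (a) is followed by \textsc{Publish}, and outcome (c) follows another operation on the oracle.

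\item Publishing an anchor or a spoke affects at most $2D$ certificates. It takes $\Ot(D)$ time, including a possible release, and gains $\Omega(\theta^2D)$. Publishing a token affects at most $\gamma\cdot4\lambda^2D$ certificates. It takes $\Ot(\gamma^4)$ time and gains $\gamma^4/4$.

\item \textsc{Place} changes $O(\lambda\gamma)$ prices, in $\Ot(\gamma^5)$ time. It leads to the creation or release of a token, which gains $A/4$.

\item Tokens are created or released $t=O(K/A)$ times, so at most $\gamma(nJ+t)$ forest links are created or destroyed. Each costs $\Ot(\gamma^3)$ time. This covers computing its price, switching off its certificates, flushing it at most $\lambda+1$ times from its destruction on, and one abandoned step 4(c). Together with the update time of Lemma~\ref{lem:cover}, the total is $\Ot(\gamma^4(nJ+t))=\Ot(M)$.
\end{itemize}
Every iteration rests, halts, or is charged above. Its remaining work is $\Ot(1)$, apart from at most one failed query, which occurs only with a \textsc{Place} or a destroyed link. The number of iterations is polynomial and each changes the flows by a polynomial amount, so all prices are polynomially bounded, as Lemma~\ref{lem:oracle} requires. The total time is $\Ot(M)$.
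\end{proof}

\end{document}
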